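# The T(1) theorem under Hörmander's condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the David–Journé T(1) theorem holds for every kernel satisfying Hörmander's integral condition, on $\mathbb R^n$ and on every space of homogeneous type. No modulus of continuity and no pointwise size bound are assumed. This gives necessary and sufficient cancellation conditions for such a kernel to define a bounded singular integral, with consequences for Hardy and local Hardy spaces. We also show that the theorem fails on $\mathbb R$ if the supremum in Hörmander's condition is replaced by an average.

## 1. Introduction

Coacalle, Picon and Vasconcelos [CPV] study which cancellation conditions make a singular integral bounded on the local Hardy spaces of a space of homogeneous type. Like most work of this kind, they assume that the kernel is Hölder continuous and that the operator is bounded on $L^2$. The T(1) theorem of David and Journé [DJ] reduces the second assumption to cancellation conditions; see [AH] for spaces of homogeneous type.

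Hölder continuity is much more than the classical theory needs. Hörmander's integral condition suffices to pass from $L^2$ to $L^p$ and to the endpoint $p=1$ [Hö, CW]. For convolution kernels it also suffices for the $L^2$ theory [BCP]. Whether it suffices for the T(1) theorem has remained open, even on the line. Yang [Y] calls Hörmander's condition the "ultimate goal" of this line of research, and Lerner and Ombrosi [LO, §4] ask for the minimal regularity under which the theorem holds.

The previous results require a modulus of continuity $\omega$, pointwise or integrated, that is uniform in position and scale and satisfies
$$\int_0^1\omega(t)\Big(1+\log\frac1t\Big)^{\alpha}\frac{dt}{t}<\infty .$$
After work of Meyer [Me] and Han–Hofmann [HH], the exponent $\alpha=1/2$ was reached by Figiel [F] and Deng–Yan–Yang [DYY]. It was extended to non-doubling measures in [GH]. In November 2026, Li [Li] obtained $\alpha=0$, the Dini condition, for kernels on $\mathbb R^n$ with pointwise size and regularity bounds.

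Hörmander's condition provides no modulus of continuity at all. We prove that it is nevertheless sufficient.

### Setting

Let $(X,d)$ be a metric space with a Borel measure $\mu$ such that
$$0<\mu(B(x,2r))\le C_\mu\,\mu(B(x,r))<\infty .$$
We write $dx$ for $d\mu(x)$ and $\langle f,g\rangle=\int fg$. Quasi-metric spaces are covered too. A small power of a quasi-metric is comparable to a metric [MS], and this change only affects constants and turns Hölder test functions into Lipschitz ones.

A *kernel* is a Borel function $K(x,y)$, $x\neq y$, that is integrable on $E\times F$ whenever $E,F$ are bounded sets at positive distance. Put $K^*(x,y)=K(y,x)$. Fix $\kappa\ge2$. *Hörmander's condition* is
$$\int_{d(x,y)\ge\kappa d(x,x')}|K(x,y)-K(x',y)|\,dy\le A\qquad(x\ne x').\tag{H}$$

Let $\mathcal V$ be the space of Lipschitz functions with bounded support. A bilinear form $\langle Tf,g\rangle$ on $\mathcal V$ *has kernel* $K$ if it equals $\iint K(x,y)f(y)g(x)\,dy\,dx$ whenever the supports of $f$ and $g$ are at positive distance. Its transpose is denoted by $T^*$.

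A *bump* for $B=B(x,r)$ is a function $\varphi$ that vanishes outside $B$ and satisfies $|\varphi|\le1$ and $\operatorname{Lip}\varphi\le1/r$. The form $T$ is *weakly bounded* if $|\langle T\varphi,\psi\rangle|\le \|T\|_{\rm WB}\,\mu(B)$ for all balls $B$ and all bumps $\varphi,\psi$ for $B$.

Suppose that $g\in\mathcal V$ has mean zero and vanishes outside $B(x_0,r/\kappa)$. Take $\theta\in\mathcal V$ with $0\le\theta\le1$ and $\theta=1$ on $B(x_0,r)$. As usual, set
$$\langle T1,g\rangle=\langle T\theta,g\rangle+\int(1-\theta(y))\Big(\int K(x,y)g(x)\,dx\Big)dy .\tag{1.1}$$
By (H), the last term is at most $A\|g\|_1$ in absolute value. The sum does not depend on $\theta$. We write $T1\in\mathrm{BMO}$ if this functional is given by a BMO function.

Implicit constants depend only on $C_\mu$ and $\kappa$, unless stated otherwise.

### Results

**Theorem A.** *Let $T$ have kernel $K$, where $K$ and $K^*$ satisfy (H). Then $T$ extends to a bounded operator on $L^2(X)$ if and only if $T$ is weakly bounded and $T1,T^*1\in\mathrm{BMO}$. Moreover,*
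$$\|T\|_{L^2\to L^2}\lesssim A+\|T\|_{\rm WB}+\|T1\|_{\rm BMO}+\|T^*1\|_{\rm BMO}.$$

On $\mathbb R^n$ one may instead use $C_c^\infty$ test functions and bumps normalized in any fixed $C^M$. The proof is the same, since all cutoffs used in it are then smooth. Thus Theorem A contains the main theorem of [Li].

The next statement involves only the kernel. It extends the theorem of Benedek, Calderón and Panzone [BCP] to non-convolution kernels. Consider the following conditions, for all $x,x_0\in X$ and $0<r<R$:
$$\int_{r\le d(x,y)<2r}|K(x,y)|\,dy\le A,\tag{S}$$
$$\int_{B(x_0,R)}\Big|\int_{r\le d(x,y)<R}K(x,y)\,dy\Big|\,dx\le A\,\mu(B(x_0,R)).\tag{C}$$

**Theorem B.** *Let $K$ and $K^*$ satisfy (H). Then $K$ is the kernel of a bounded operator on $L^2(X)$ if and only if $K$ and $K^*$ satisfy (S) and (C) with some constant. If all these conditions hold with constant $A$, the truncations*
$$T_{r,R}f(x)=\int_{r\le d(x,y)<R}K(x,y)f(y)\,dy$$
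*satisfy $\sup_{r<R}\|T_{r,R}\|_{L^2\to L^2}\lesssim A$.*

An *atom* is a function $a$ that vanishes outside a ball $B$ and satisfies $\|a\|_2\le\mu(B)^{-1/2}$ and $\int a=0$. For a *local atom*, the last condition is imposed only if $B$ has radius less than $1$. The spaces $H^1(X)$ and $h^1(X)$ consist of the $\ell^1$-sums of atoms and of local atoms, respectively.

**Corollary C.** *Let $T$ satisfy the equivalent conditions of Theorem A. Then $T$ is bounded on $L^p$ for $1<p<\infty$, is of weak type $(1,1)$, and is bounded from $H^1$ to $L^1$. It is bounded from $h^1$ to $L^1$ if and only if*
$$\sup_y\int_{d(x,y)\ge1}|K(x,y)|\,dx<\infty.\tag{1.2}$$

The $h^1\to L^1$ bound in [CPV] assumes $L^2$ boundedness, Hölder regularity and pointwise power decay.

Suzuki [Su] showed that the passage from $L^2$ to $L^p$ survives if (H) is weakened to an averaged condition, his BMO Hörmander condition. On the line it can be written as
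$$\sup_B\frac1{|B|^2}\int_B\int_B\int_{\mathbb R\setminus2B}|K(x,y)-K(x',y)|\,dy\,dx\,dx'<\infty,\tag{H$_*$}$$
where $B$ ranges over intervals. The T(1) theorem does not survive this weakening.

**Theorem D.** *There is a symmetric, weakly bounded form $T$ on $\mathbb R$ with $T1=T^*1\in L^\infty$, whose kernel satisfies $|K(x,y)|\le|x-y|^{-1}$ and (H$_*$), and which is not bounded on $L^2(\mathbb R)$.*

### Method

We cut $K$ into annular pieces $K_s$ and regard $x\mapsto K_s(x,\cdot)$ as an $L^1$-valued random variable. Condition (H) says that, at generation $i$ of the dyadic filtration, the pieces with $s\le i$ are known up to a bounded *total* error. It gives no rate for any single piece.

Lemma 1 produces successive approximations of the pieces, at times adapted to the two test functions. Each correction is paid for by the increase of a bounded potential $\Theta$. The level sets of $\Theta$ define stopping times, to which martingale orthogonality applies. The potential is in the spirit of the work functions used for online algorithms, and its slicing into levels was suggested by online colouring of intervals.

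Apart from standard dyadic theory, the proof of Theorems A and B uses only Christ's cubes and two known variational inequalities. These are stated in §3.

## 2. A decomposition lemma

In this section $\Omega$ is a finite set whose points have positive measure. We fix a filtration $\mathcal F_0\subset\dots\subset\mathcal F_N=2^\Omega$ with conditional expectations $E_j$. An *interval* is a set of consecutive integers in $[0,N]$.

A *gauge* with constant $L\ge1$ assigns to each interval $I$ a nonnegative $\mathcal F_{\max I}$-measurable function $w(I)$. We require $w(\emptyset)=0$ and
$$\big(w(I')^2+w(I'')^2\big)^{1/2}\le w(I)\le L\big(w(I')+w(I'')\big)\tag{2.1}$$
whenever the interval $I$ is the disjoint union of the intervals $I'$ and $I''$. In particular, $w$ is monotone under inclusion. Put
$$[w]=\sup\int_\Omega\sum_k w\big((\tau_{k-1},\tau_k]\big),$$
where the supremum is over all sequences of stopping times $0=\tau_0\le\tau_1\le\dots\le\tau_m=N$.

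**Lemma 1.** *Let $w$ be a gauge and $\mathcal B$ a normed space. Suppose that $b_1,\dots,b_N:\Omega\to\mathcal B$ satisfy, pointwise,*
$$\sum_{s=1}^i\|b_s-E_ib_s\|\le1\qquad(1\le i\le N).\tag{2.2}$$
*Then there are $\mathcal F_j$-measurable functions $c_{s,j}:\Omega\to\mathcal B$, for $1\le s\le j\le N$, such that*
$$b_s=\sum_{j=s}^Nc_{s,j},\qquad \int_\Omega\sum_{s<j}w\big([s,j)\big)\,\|c_{s,j}\|\le C_L[w].$$
*The constant $C_L$ depends only on $L$.*

**Proof.** All constructions are made pointwise on $\Omega$.

*Step 1: the potential.* For a nonnegative vector $\nu=(\nu_i)_{i=0}^N$ put
$$\phi_s(\nu)=\inf_{z\in\mathcal B}\sum_{i\ge s}\nu_i\|E_ib_s-z\|.$$
This function of $\nu$ is nonnegative, positively homogeneous, superadditive and upper semicontinuous. For a nonempty interval $I$ define
$$\Theta(I)=\max_\nu\sum_{\min I<s\le\max I}\phi_s(\nu),$$
where $\nu$ ranges over the probability vectors supported in $I$.

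The function $\Theta(I)$ is $\mathcal F_{\max I}$-measurable, is monotone in $I$, and vanishes if $I$ is a singleton. Taking $z=b_s$ and using (2.2) gives $0\le\Theta\le1$.

Choose an $\mathcal F_{\max I}$-measurable maximizer $\nu^I$. For $s\le\min I$ set
$$z_s^I=\sum_{i\in I}\nu_i^I\,E_ib_s .$$

Let $G\subset[1,N]$, $W$ and $W'$ be nonempty intervals with $\min W,\min W'\ge\max G$. Put $\widehat G=[\min G-1,\max(W\cup W')]$. We claim that
$$\sum_{s\in G}\|z_s^W-z_s^{W'}\|\le2\Theta(\widehat G)-\Theta(W)-\Theta(W').\tag{2.3}$$

Indeed, testing $\Theta(\widehat G)$ with $(\nu^W+\nu^{W'})/2$ gives
$$2\Theta(\widehat G)\ge\sum_{\min G\le s\le\max\widehat G}\phi_s(\nu^W+\nu^{W'}).$$
By superadditivity, the terms with $s>\max G$ add up to at least $\Theta(W)+\Theta(W')$. For $s\in G$, both probability vectors are supported in $[s,N]$. Convexity of the norm then gives
$$\phi_s(\nu^W+\nu^{W'})\ge\inf_z\big(\|z_s^W-z\|+\|z_s^{W'}-z\|\big)\ge\|z_s^W-z_s^{W'}\|.$$
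This proves (2.3).

*Step 2: the approximations.* For $n\in\mathbb Z$, partition $[1,N]$ into intervals from left to right. End each interval as soon as its gauge exceeds $2^n$, or at $N$. Call this partition $\mathcal P_n$.

For $s\in J\in\mathcal P_n$, let $\alpha_n(s)=\max J$. Let $\beta_n(s)$ be the least $j\ge\alpha_n(s)$ with $w([\alpha_n(s),j])>2^n$, or $N$ if there is none. Put
$$W_n(s)=[\alpha_n(s),\beta_n(s)],\qquad z_n(s)=z_s^{W_n(s)}.$$
The times $s\le\alpha_n(s)\le\beta_n(s)$ are stopping times, and $z_n(s)$ is $\mathcal F_{\beta_n(s)}$-measurable.

Both $[\min J,\alpha_n(s))$ and $[\alpha_n(s),\beta_n(s))$ have gauge at most $2^n$. Hence
$$w\big([s,\beta_n(s))\big)\le2L\,2^n,\qquad\text{and}\qquad w(W_n(s))>2^n\ \text{ if }\beta_n(s)<N.\tag{2.4}$$
If $2^n\ge w([1,N])$, then $W_n(s)=\{N\}$ and $z_n(s)=b_s$.

Choose $n_0$ so that $2L2^{n_0}$ is smaller than every positive value of $w$. Put $\sigma_n(s)=\max(\beta_n(s),\beta_{n+1}(s))$ and
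$$c_{s,j}=1_{\{\beta_{n_0}(s)=j\}}\,z_{n_0}(s)+\sum_{n\ge n_0}1_{\{\sigma_n(s)=j\}}\big(z_{n+1}(s)-z_n(s)\big).$$
Then $c_{s,j}$ is $\mathcal F_j$-measurable and $\sum_jc_{s,j}=b_s$. By (2.4), the first term occurs only where $w([s,j))=0$.

A *cell of level $n$* is a nonempty intersection of an interval of $\mathcal P_n$ with an interval of $\mathcal P_{n+1}$. We regard cells of different levels as different. On a cell $G$ of level $n$, the objects $W_n(s)$, $W_{n+1}(s)$ and $\sigma_n(s)$ do not depend on $s$. Call them $W_G$, $W_G'$ and $\sigma_G$, and put
$$\widehat G=[\min G-1,\sigma_G],\qquad D_G=\sum_{s\in G}\|z_{n+1}(s)-z_n(s)\|.$$
By (2.4),
$$w\big([\min G,\sigma_G)\big)\le4L\,2^n.\tag{2.5}$$
It therefore suffices to prove $\int\Sigma\le C_L[w]$, where
$$\Sigma=\sum_{n:\ 2^{n_0}\le2^n<w([1,N])}\ \ \sum_{G\text{ of level }n}2^nD_G .$$

*Step 3: bounded overlap.* We show that, for each $n$, an integer $t$ lies in $\widehat G$ for at most $M=32L^2+4$ cells $G$ of level $n$.

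Such cells satisfy $\min G\le t+1$ and $\sigma_G\ge t$. Let $a$ be the smallest of their left endpoints. By (2.5), $w([a,t))\le4L2^n$.

Every interval of $\mathcal P_n$ or $\mathcal P_{n+1}$ contained in $[a,t)$ has gauge greater than $2^n$. By the first inequality in (2.1), each of the two partitions has at most $16L^2$ such intervals. So each has at most $16L^2+1$ intervals beginning in $[a,t)$. Hence at most $M$ cells begin in $[a,t+1]$.

*Step 4: summation.* By (2.3), $D_G\le2$. By Step 3 with $t=N$, the cells with $\sigma_G=N$ contribute at most $4M\,w([1,N])$ to $\Sigma$.

For any other cell $G$ of level $n$, let $V_G$ be whichever of $W_G,W_G'$ has the smaller value of $\Theta$. Then $V_G\subset\widehat G$, and $w(V_G)>2^n$ by (2.4). Moreover, (2.3) gives
$$D_G\le2\big(\Theta(\widehat G)-\Theta(V_G)\big)=2\int_0^11_{\{\Theta(V_G)\le u<\Theta(\widehat G)\}}\,du.\tag{2.6}$$

Fix $u\in[0,1)$. Put $\tau_0=0$. Let $\tau_k$ be the least $j>\tau_{k-1}$ with $\Theta([\tau_{k-1},j])>u$, or $N$ if there is none. These are stopping times. Write $I_k^u=(\tau_{k-1},\tau_k]$.

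Suppose that $\Theta(V_G)\le u<\Theta(\widehat G)$. We make two observations.

* The interval $V_G$ meets at most two of the blocks $I_k^u$. Otherwise it would contain some $[\tau_{k-1},\tau_k]$ with $\tau_k<N$, which forces $\Theta(V_G)>u$. By (2.1), $V_G$ therefore meets a block $I_k^u$ with $2^n<2L\,w(I_k^u)$. Assign $G$ to this block.
* The interval $\widehat G$ contains one of the times $\tau_l$. Otherwise it would lie in some $[\tau_{l-1},\tau_l-1]$, which forces $\Theta(\widehat G)\le u$. Since $\widehat G$ also meets $I_k^u$, it contains $\tau_{k-1}$ or $\tau_k$.

By Step 3, at most $2M$ cells of each level are assigned to a given block $I_k^u$. Only levels with $2^n<2Lw(I_k^u)$ occur. So the sum of $2^n$ over the cells assigned to this block is at most $8LM\,w(I_k^u)$.

Together with (2.6), this gives
$$\Sigma\le4M\,w([1,N])+16LM\int_0^1\sum_kw(I_k^u)\,du .$$
Integrating over $\Omega$ yields $\int\Sigma\le20LM\,[w]$. ∎

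## 3. Uniform bounds for the truncations

In this section $K$ and $K^*$ satisfy (H), (S) and (C) with $A=1$. We prove that $\|T_{r,R}\|_{L^2\to L^2}\lesssim1$.

### 3.1. Dyadic cubes

By [Ch, Theorem 11], there are constants $\delta\in(0,1)$ and $\eta>0$, and nested partitions $\mathcal D_k$ ($k\in\mathbb Z$) of $X$ up to a null set, with the following properties. Each $Q\in\mathcal D_k$ has diameter $\lesssim\delta^k$, contains a ball of radius $\gtrsim\delta^k$, and satisfies
$$\mu\{x\in Q:d(x,X\setminus Q)\le t\delta^k\}\lesssim t^\eta\mu(Q)\qquad(t>0).\tag{3.1}$$

Two cubes of $\mathcal D_k$ are *neighbours* if their distance is at most $2\delta^k$. By doubling, a cube has boundedly many children and neighbours, all of measure comparable to its own.

Let $\mathcal F_k$ be generated by $\mathcal D_k$, with conditional expectation $E_k$. For $k\ge0$ write $f_k=E_kf$ and $\Delta_kf=f_k-f_{k-1}$, with the convention $f_{-1}=0$. Let $f_Q$ be the average of $f$ on $Q$. For $x\in Q\in\mathcal D_i$ put
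$$\omega_if(x)=\max\{|f_{Q'}-f_Q|:Q'\text{ is a neighbour of }Q\}.$$
We have
$$\sum_{i\ge0}\|\omega_if\|_2^2\lesssim\|f\|_2^2.\tag{3.2}$$

To see this, let $h$ be $\mathcal F_k$-measurable, with $k\le i$. If neighbours $Q,Q'\in\mathcal D_i$ have $h_Q\ne h_{Q'}$, then each lies within distance $C\delta^i$ of the complement of its ancestor in $\mathcal D_k$. Using $|h_Q-h_{Q'}|\le|h_Q|+|h_{Q'}|$ and (3.1), we get
$$\|\omega_ih\|_2^2\lesssim\delta^{\eta(i-k)}\|h\|_2^2.$$
Since $\omega_if\le\sum_{k=0}^i\omega_i(\Delta_kf)$, Young's inequality for sequences gives (3.2).

### 3.2. Annular pieces

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put
$$\psi_s(x,y)=\chi\big(d(x,y)/\delta^s\big)-\chi\big(d(x,y)/\delta^{s+1}\big),\qquad K_s=K\psi_s .$$
Let $T_s$ be the integral operator with kernel $K_s$. This kernel is supported where $\delta^{s+1}\le d(x,y)\le2\delta^s$.

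By (S) and Schur's test, $T_{r,R}$ differs from a sum of consecutive $T_s$ by an operator of norm $O(1)$. After rescaling $d$, it suffices to bound $\sum_{s=1}^mT_s$ uniformly in $m$. From now on we set $K_s=0$ unless $1\le s\le m$. Write $\gamma_s=T_s1$.

The following estimates hold, as do their analogues for $K^*$:
$$\sup_x\|K_s(x,\cdot)\|_1\lesssim1,\tag{3.3}$$
$$\sum_{s\le i}\|K_s(x,\cdot)-K_s(x',\cdot)\|_1\lesssim1\qquad(x,x'\in Q\in\mathcal D_i),\tag{3.4}$$
$$\int_Q\Big|\sum_{s\ge i}\gamma_s\Big|\lesssim\mu(Q)\qquad(Q\in\mathcal D_i,\ i\ge0).\tag{3.5}$$

Estimate (3.3) follows from (S).

For (3.4), fix a large constant $m_0$. The terms with $s>i-m_0$ are controlled by (3.3). For the others, use
$$|K_s(x,y)-K_s(x',y)|\le|K(x,y)-K(x',y)|\,\psi_s(x,y)+|K(x',y)|\,|\psi_s(x,y)-\psi_s(x',y)|.$$
The first term is supported where $d(x,y)\ge\kappa d(x,x')$. Since $\sum_s\psi_s\le1$, these terms contribute at most $1$ in total, by (H). The second term is supported where $d(x',y)\approx\delta^s$, and its integral is $O(\delta^{i-s})$ by (S).

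For (3.5) with $1\le i\le m$, condition (S) gives
$$\sum_{s\ge i}\gamma_s(x)=\int_{\delta^{m+1}\le d(x,y)<\delta^i}K(x,y)\,dy+O(1).$$
Cover $Q$ by boundedly many balls of radius $\delta^i$ centred in $Q$, and apply (C). The case $i=0$ follows by summing over the children of $Q$.

By density and homogeneity, it now suffices to prove
$$\Big|\sum_s\langle T_sf,g\rangle\Big|\lesssim\mathcal E:=\|f\|_2^2+\|g\|_2^2\tag{3.6}$$
for real functions $f,g$ with bounded support that are $\mathcal F_N$-measurable for some $N\ge m$. Fix such $f$, $g$ and $N$.

### 3.3. The gauge of $f$ and $g$

For $0\le i\le j\le N$ put
$$\Pi_{i,j}(f,g)=\sum_{i<k\le j}(f_{k-1}-f_i)\Delta_kg,$$
$$e(i,j)=|f_j-f_i|^2+|g_j-g_i|^2+|\Pi_{i,j}(f,g)|+|\Pi_{i,j}(g,f)|.$$
For $i\le j\le k$ we have
$$\Pi_{i,k}(f,g)=\Pi_{i,j}(f,g)+\Pi_{j,k}(f,g)+(f_j-f_i)(g_k-g_j).$$
Hence
$$e(i,k)\le3\big(e(i,j)+e(j,k)\big).\tag{3.7}$$

For an interval $I\subset[0,N]$ let
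$$v(I)=\max\Big(\sum_ke(t_{k-1},t_k)^2\Big)^{1/2},$$
where the maximum is over increasing sequences $(t_k)$ in $I$.

We use two known inequalities. For real martingales $F,G$ with respect to the same filtration,
$$\Big\|\sup_{(t_k)}\Big(\sum_k|F_{t_k}-F_{t_{k-1}}|^4\Big)^{1/4}\Big\|_2\le C\|F\|_2,$$
$$\Big\|\sup_{(t_k)}\Big(\sum_k|\Pi_{t_{k-1},t_k}(F,G)|^2\Big)^{1/2}\Big\|_1\le C\|F\|_2\|G\|_2,$$
with an absolute constant $C$. The first is Lépingle's inequality [Lé]. The second is the case $p=q=\varrho=2$ of [KZ, Theorem 1.1].

Let $Q_0\in\mathcal D_0$, and let $0\le\tau\le\tau'\le N$ be stopping times on $Q_0$. The quantity $v((\tau,\tau'])$ depends only on martingale differences with indices in $(\tau,\tau']$. So we may apply the two inequalities to the martingales generated by $f_{\tau'}-f_\tau$ and $g_{\tau'}-g_\tau$. This gives
$$\int_{Q_0}v\big((\tau,\tau']\big)\lesssim\int_{Q_0}|f_{\tau'}-f_\tau|^2+|g_{\tau'}-g_\tau|^2.\tag{3.8}$$

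On each $Q\in\mathcal D_j$ define
$$q_j=(\omega_jf)^2+(\omega_jg)^2+\big\||\Delta_{j+1}f|^2+|\Delta_{j+1}g|^2\big\|_{L^\infty(Q)} .$$
Then $q_j$ is $\mathcal F_j$-measurable and $e(j,j+1)\le q_j$. By (3.2) and doubling, $\sum_j\int q_j\lesssim\mathcal E$. Finally, put
$$w(I)=\Big(v(I)^2+\sum_{j\in I}q_j^2\Big)^{1/2}.$$

We check that $w$ is a gauge. Measurability and the first inequality in (2.1) are clear. Let $I=I'\cup I''$ with $\max I'=j$ and $\min I''=j+1$. An increasing sequence in $I$ has at most one consecutive pair with $t\le j<t'$. For that pair, (3.7) gives
$$e(t,t')\le9\big(v(I')+q_j+v(I'')\big).$$
Thus $v(I)\le10(v(I')+q_j+v(I''))$, and (2.1) holds with $L=21$.

Let $[w]_{Q_0}$ be the quantity $[w]$ computed on $Q_0$. By (3.8) and the orthogonality of martingale increments between successive stopping times,
$$\sum_{Q_0\in\mathcal D_0}[w]_{Q_0}\lesssim\mathcal E.\tag{3.9}$$
Applying (3.7) to the times $s,\,j-1,\,j$ also gives
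$$e(s,j)\le6\,w\big([s,j)\big)\qquad(s\le j),\tag{3.10}$$
the case $s=j$ being trivial.

### 3.4. Applying the lemma

Let $\mathcal B=L^1(X)$. For $x\in Q\in\mathcal D_N$ put
$$b_s(x)=\frac1{\mu(Q)}\int_QK_s(x',\cdot)\,dx'\in\mathcal B .$$
By (3.4), these functions satisfy (2.2) up to a constant factor.

Apply Lemma 1 on each $Q_0\in\mathcal D_0$, viewed as the finite set of its subcubes in $\mathcal D_N$. With $m_{s,j}=\|c_{s,j}\|_{\mathcal B}$, estimate (3.9) gives
$$\Lambda:=\sum_{s<j}\int_X m_{s,j}\,w\big([s,j)\big)\lesssim\mathcal E.\tag{3.11}$$

Let $h$ be $\mathcal F_N$-measurable with bounded support, and suppose that $E_sh=0$. Then, in $L^1(X)$,
$$T_s^*h=\int b_s(x)h(x)\,dx=\sum_{j>s}\int c_{s,j}(x)\,E_jh(x)\,dx.$$
Therefore
$$\|T_s^*h\|_1\le\sum_{j>s}\int m_{s,j}\,|E_jh|.\tag{3.12}$$
The gauge is symmetric in $f$ and $g$, and the same construction applies to $K^*$.

### 3.5. Proof of (3.6)

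Put
$$U_s=\sum_{i=0}^sf_{i-1}\Delta_ig,\qquad V_s=\sum_{i=0}^sg_{i-1}\Delta_if,\qquad D_s=\sum_{i=0}^s\Delta_if\,\Delta_ig .$$
Telescoping gives
$$f_s(y)g_s(x)=\sum_{i=0}^s\big[f_i(y)\Delta_ig(x)+g_{i-1}(x)\Delta_if(y)\big]=U_s(x)+V_s(y)+D_s(x)+R_s(x,y),$$
where
$$R_s(x,y)=\sum_{i=0}^s\big[(f_i(y)-f_i(x))\Delta_ig(x)+(g_{i-1}(x)-g_{i-1}(y))\Delta_if(y)\big].$$
We also have
$$f_s(g-g_s)=U_N-U_s-\Pi_{s,N}(f,g),\qquad g_s(f-f_s)=V_N-V_s-\Pi_{s,N}(g,f).$$

Now split $f=f_s+(f-f_s)$ and $g=g_s+(g-g_s)$. (A smooth version of this splitting is used in [Li].) The identities above yield
$$\begin{aligned}f(y)g(x)={}&U_N(x)+V_N(y)&&\text{(i)}\\&+D_s(x)&&\text{(ii)}\\&+R_s(x,y)&&\text{(iii)}\\&-\Pi_{s,N}(f,g)(x)-\Pi_{s,N}(g,f)(y)&&\text{(iv)}\\&+(f_s(y)-f_s(x))(g-g_s)(x)+(g_s(x)-g_s(y))(f-f_s)(y)\quad&&\text{(v)}\\&+(f-f_s)(y)\,(g-g_s)(x).&&\text{(vi)}\end{aligned}$$
We multiply by $K_s(x,y)$, integrate, and sum over $s$. In (i), (iv) and (v) we treat only the first term. The second is handled in the same way, with $K^*$ in place of $K$.

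**(i)** The contribution is
$$\int\gamma\,U_N=\sum_{i\ge1}\int f_{i-1}\,\Delta_i\gamma\,\Delta_ig,\qquad\gamma=\sum_s\gamma_s.$$
On $Q\in\mathcal D_i$, the function $\sum_{s<i}\gamma_s$ has oscillation $O(1)$ by (3.4). Together with (3.5), this shows that $\gamma$ has bounded mean oscillation over the cubes of generations $i\ge0$. The standard dyadic paraproduct estimate (John–Nirenberg and Carleson embedding) gives the bound $C\|f\|_2\|g\|_2$.

**(ii)** The contribution is $\sum_i\int\Delta_if\,\Delta_ig\sum_{s\ge i}\gamma_s$. Since $\Delta_if\,\Delta_ig$ is $\mathcal F_i$-measurable, (3.5) bounds it by $C\sum_i\int|\Delta_if\,\Delta_ig|\lesssim\mathcal E$.

**(iii)** Let $i\le s$ and $K_s(x,y)\ne0$. Then $|f_i(y)-f_i(x)|\le\omega_if(x)$. This difference vanishes unless $x$ is within $2\delta^s$ of the complement of its cube in $\mathcal D_i$. By (3.1) and (3.3),
$$\iint|K_s(x,y)|\,|f_i(y)-f_i(x)|\,|\Delta_ig(x)|\,dy\,dx\lesssim\delta^{\eta(s-i)}\int\omega_if\,|\Delta_ig|.$$
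The other part of $R_s$ vanishes for $i=0$. For $i\ge1$ it is bounded in the same way by $C\delta^{\eta(s-i)}\int\omega_{i-1}g\,|\Delta_if|$. Summing over $s\ge i$ and then over $i$, and using (3.2), we get $O(\mathcal E)$.

**(iv)** Let $h=\Pi_{s,N}(f,g)$. Then $E_sh=0$, and $E_jh=\Pi_{s,j}(f,g)$ for $j\geq s$. By (3.12) and (3.10),
$$\Big|\iint K_s(x,y)h(x)\,dy\,dx\Big|\le\|T_s^*h\|_1\le6\sum_{j>s}\int m_{s,j}\,w\big([s,j)\big).$$
The sum over $s$ is at most $6\Lambda$.

**(v)** For $Q\in\mathcal D_s$ let $h^Q=1_Q(g-g_s)$. The contribution of $x\in Q$ is
$$\int(f_s(y)-f_Q)\,T_s^*h^Q(y)\,dy.$$
The function $T_s^*h^Q$ vanishes almost everywhere outside the neighbours of $Q$. So (3.12) bounds this contribution by
$$\sum_{j>s}\int_Qm_{s,j}\,\omega_sf\,|g_j-g_s|.$$
For $j>s$ we have $\omega_sf\,|g_j-g_s|\le q_s+e(s,j)\le7w([s,j))$. The sum over $Q$ and $s$ is therefore at most $7\Lambda$.

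**(vi)** Fix $s$. For $n\in\mathbb Z$, let $\rho_n$ be the least $j\in[s,N]$ with $w([s,j])>4^n$, or $N$ if there is none. These are stopping times, nondecreasing in $n$. Put
$$F_n=f_{\rho_n}-f_s,\qquad G_n=g_{\rho_n}-g_s.$$
Since $w([s,\rho_n))\le4^n$, estimate (3.10) gives $|F_n|+|G_n|\lesssim2^n$ on $X$.

The gauge takes only finitely many values. Hence $F_n=G_n=0$ for very negative $n$, while $F_n=f-f_s$ and $G_n=g-g_s$ for large $n$. Telescoping gives
$$\langle T_s(f-f_s),g-g_s\rangle=\sum_n\langle T_sF_{n+1},G_{n+1}-G_n\rangle+\sum_n\langle T_s(F_{n+1}-F_n),G_n\rangle .$$

Let $h_n=G_{n+1}-G_n$. By optional stopping, $E_sh_n=0$ and
$$E_jh_n=g_{j\wedge\rho_{n+1}}-g_{j\wedge\rho_n}.$$
This function is $O(2^n)$. It vanishes unless $\rho_n<j$, and in that case $w([s,j))>4^n$. By (3.12),
$$\sum_n|\langle T_sF_{n+1},h_n\rangle|\lesssim\sum_{j>s}\int m_{s,j}\sum_{n:\,4^n<w([s,j))}4^n\lesssim\sum_{j>s}\int m_{s,j}\,w\big([s,j)\big).$$
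The sum over $s$ is $O(\Lambda)$. The second telescoping sum is estimated in the same way, using $K^*$.

By (3.11), each of the six contributions is $O(\mathcal E)$. This proves (3.6), and with it the uniform bound for $T_{r,R}$. ∎

## 4. Proofs of Theorems A and B and Corollary C

**Sufficiency in Theorem B.** By §3, the operators $T_{1/n,n}$ are uniformly bounded. Any cluster point in the weak operator topology has kernel $K$ and norm $O(A)$.

**Necessity in Theorem A.** This is classical. A bounded operator is weakly bounded. If $g\in\mathcal V$ has mean zero and vanishes outside a ball $B$, then (1.1) gives
$$|\langle T1,g\rangle|\lesssim(\|T\|+A)\,\mu(B)^{1/2}\|g\|_2.$$
By the Riesz representation theorem, $T1\in\mathrm{BMO}$. The same holds for $T^*1$.

**Sufficiency in Theorem A.** Normalize so that
$$A+\|T\|_{\rm WB}+\|T1\|_{\rm BMO}+\|T^*1\|_{\rm BMO}\le1.$$
Put $\theta_{x,r}=\chi(d(x,\cdot)/r)$. Let $u_{x,r}$ be the multiple of $\theta_{x,r/(2\kappa)}$ with integral $1$. It vanishes outside $B(x,r/\kappa)$.

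*Step 1: (S) holds.* Fix $x_0$ and $r$. Cover the annulus $\{r\le d(x_0,\cdot)<2r\}$ by boundedly many balls $B'=B(y_0,r/(4\kappa))$ centred in it. For one such ball, put
$$u=u_{x_0,r/4},\qquad u'=u_{y_0,r/4},\qquad k(y)=\int K(x,y)u(x)\,dx\quad(y\in B').$$

By (H) for $K^*$, the oscillation of $k$ on $B'$ is at most $\|u\|_\infty\lesssim1/\mu(B')$. By weak boundedness,
$$\Big|\int ku'\Big|=|\langle Tu',u\rangle|\lesssim1/\mu(B').$$
Hence $\int_{B'}|k|\lesssim1$. By (H) for $K$, we also have $\int_{B'}|K(x_0,y)-k(y)|\,dy\le1$. Summing over the balls $B'$ gives (S). The same argument applies to $K^*$.

*Step 2: (C) holds.* Let $b=T1$ and $r<R$. Apply (1.1) with $g=u_{x,r}-u_{x,R}$ and $\theta=\theta_{x,R}$. By weak boundedness, $\langle T\theta_{x,t},u_{x,t}\rangle=O(1)$ for every $t>0$. Therefore
$$\begin{aligned}\int b\,(u_{x,r}-u_{x,R})&=\langle T(\theta_{x,R}-\theta_{x,r}),u_{x,r}\rangle+O(1)\\&=\int_{r\le d(x,y)<R}K(x,y)\,dy+O(1).\end{aligned}$$
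The last equality uses the kernel representation, (H) and (S).

By doubling, $u_{x,t}(y)\lesssim1_{\{d(x,y)<t\}}/\mu(B(y,t))$. Hence $\int u_{x,t}(y)\,dx\lesssim1$. Let $B=B(x_0,R)$ and $2B=B(x_0,2R)$. Replace $b$ by $b-b_{2B}$ in the identity above, and integrate over $x\in B$. This gives
$$\int_B\Big|\int_{r\le d(x,y)<R}K(x,y)\,dy\Big|\,dx\lesssim\int_{2B}|b-b_{2B}|+\mu(B)\lesssim\mu(B).$$
The same argument applies to $K^*$.

*Step 3: the remainder.* By the sufficiency in Theorem B, there is an operator $T'$ with kernel $K$ and norm $O(1)$. The form $S=T-T'$ has kernel $0$, and $\|S\|_{\rm WB}\lesssim1$.

Let $f,g\in\mathcal V$ and $0<r\le1$. Take a maximal $r$-separated set $\{x_i\}$, and put $\varphi_i=\theta_{x_i,r}/\sum_j\theta_{x_j,r}$. Then
$$\langle Sf,g\rangle=\sum_{d(x_i,x_j)\le5r}\langle S(f\varphi_i),g\varphi_j\rangle .$$
In each term, $f\varphi_i$ and $g\varphi_j$ are multiples of bumps for $B(x_i,7r)$. The two factors are $O(|f(x_i)|+C_fr)$ and $O(|g(x_i)|+C_gr)$, with $C_f,C_g$ independent of $r$. Thus
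$$|\langle Sf,g\rangle|\lesssim\sum_{i:\,f\varphi_i\ne0}\mu(B(x_i,r/2))\,\big(|f(x_i)|+C_fr\big)\big(|g(x_i)|+C_gr\big).$$
The balls in this sum are disjoint and lie in a fixed bounded set. Letting $r\to0$ gives $|\langle Sf,g\rangle|\lesssim\int|fg|$. This proves Theorem A.

**Necessity in Theorem B.** Combine the necessity in Theorem A with Steps 1 and 2. ∎

**Proof of Corollary C.** Once $T$ is bounded on $L^2$, the weak type $(1,1)$ and $L^p$ bounds follow from (H) by the Calderón–Zygmund theorem of [CW]. By (S) and density, the kernel representation extends to $L^2$ functions with bounded, separated supports.

Let $a$ be a local atom for $B(x_0,r)$. The $L^2$ bound controls $\int_{B(x_0,\kappa r)}|Ta|$. If $\int a=0$, the integral over the complement is at most $A$, by (H) for $K^*$. If $r\ge1$, it is controlled by (1.2).

Atomic series converge in $L^1$. So the weak type $(1,1)$ bound allows us to apply $T$ term by term. This proves the $H^1\to L^1$ bound, and the $h^1\to L^1$ bound under (1.2).

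Conversely, $u_{y,1}$ is a bounded multiple of a local atom for $B(y,1)$. By (H) for $K^*$,
$$\int_{d(x,y)\ge1}|K(x,y)-Tu_{y,1}(x)|\,dx\le A .$$
So boundedness from $h^1$ to $L^1$ implies (1.2). ∎

## 5. Proof of Theorem D

The example uses the mechanism behind the infinite 2-variation of Brownian motion. When there are enough scales, a random walk makes unusually large increments on disjoint intervals covering a fixed proportion of its lifetime.

For $j\ge1$ let $r_j(x)=\operatorname{sgn}\cos(2^{j-1}\pi x)$. These functions are $2$-periodic. They are independent random signs with respect to the mean $\mathbb E$ over a period.

Let $E_i$ denote averaging over dyadic intervals of length $2^{-i}$. On functions of the $r_j$, it integrates out the signs with $j>i$. The function $r_j$ jumps exactly at the odd multiples of $2^{-j}$. Hence, on two adjacent dyadic intervals of length $2^{-i}$, the vectors $(r_1,\dots,r_i)$ differ in at most one coordinate.

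**Coefficients.** Fix $\lambda\ge2$, let $Z$ be a standard Gaussian variable, and put
$$h(t)=\min\big(1,(t-\lambda)_+\big),\qquad p=\mathbb Eh(Z),\qquad m=\lfloor1/(8p)\rfloor.$$
Then $1/16\le pm\le1/8$. Choose an integer $\Gamma\ge2$ such that $\mathbb E[h(Z)h(Z')]<2p^2$ whenever $Z,Z'$ are jointly Gaussian standard variables with correlation in $[0,\Gamma^{-1/2}]$.

Let $n$ be large and $N=2n\Gamma^{m-1}$. For each $l=0,\dots,m-1$, cut $\{1,\dots,N\}$ into consecutive intervals of length $2n\Gamma^l$. Let $\mathcal I$ be the resulting nested family. Its cardinality does not depend on $n$. Below, $o(1)$ refers to $n\to\infty$ with $\lambda$ fixed.

For $I\in\mathcal I$, let $I^-$ and $I^+$ be its left and right halves, and let $c(I)=\max I^-$. Define
$$Z_I=|I^+|^{-1/2}\sum_{j\in I^+}r_j,\qquad h_I=h(Z_I),$$
$$a_I=E_{\max I}\Big[h_I\prod_{I'\supsetneq I}(1-h_{I'})\Big],\qquad\tilde a_I=a_I-E_{c(I)}a_I.$$
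Then $0\le a_I\le h_I$ and $\mathbb Ea_I\ge\mathbb Eh_I-\sum_{I'\supsetneq I}\mathbb E[h_Ih_{I'}]$.

For $I'\supsetneq I$, the correlation of $Z_I$ and $Z_{I'}$ lies in $[0,\Gamma^{-1/2}]$ and does not depend on $n$. By the central limit theorem, for large $n$,
$$\mathbb Ea_I\ge p/2,\qquad E_{c(I)}a_I\le\mathbb Eh_I\le2p.\tag{5.1}$$

The intervals containing a given integer form a chain. Along this chain, the products $h_I\prod_{I'\supsetneq I}(1-h_{I'})$ add up to at most $1$. Hence
$$\sum_{I\ni i+1}E_i|\tilde a_I|\le1+2pm\le2\qquad(i\ge0).\tag{5.2}$$
Finally, changing one sign $r_j$ changes each $\tilde a_I$ by $O(mn^{-1/2})=o(1)$.

**The kernel.** Put
$$k_I(t)=\frac1{|I^-|}\sum_{s\in I^-}2^s(1-2^s|t|)_+,\qquad K_\lambda(x,y)=\frac1p\sum_{I\in\mathcal I}\tilde a_I(x)\,k_I(x-y)\,\tilde a_I(y).$$
The function $k_I$ is even, nonincreasing in $|t|$ and positive definite. It has integral $1$ and vanishes for $|t|\ge2^{-\min I}$. It also satisfies
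$$|t|\,k_I(t)+t^2|k_I'(t)|+2^{-c(I)}\|k_I\|_\infty\le C/n.\tag{5.3}$$
So the integral operator $T_\lambda$ with kernel $K_\lambda$ is bounded, symmetric and positive semidefinite on $L^2(\mathbb R)$.

If $|\psi|\le1$ and $E_{c(I)}\psi=0$, then $\psi$ has a primitive bounded by $2^{-c(I)}$. Integration by parts and (5.3) give
$$\sup_{x,r}\Big|\int_{|x-y|<r}k_I(x-y)\psi(y)\,dy\Big|\le C/n .$$
Apply this to $\psi=\tilde a_I$ and to $\psi=|\tilde a_I|-E_{c(I)}|\tilde a_I|$. Note that $E_{c(I)}|\tilde a_I|\le4p$ by (5.1). Using (5.3) as well, we obtain for large $n$
$$|K_\lambda(x,y)|\le\frac1{|x-y|},\qquad\sup_{x,r}\Big|\int_{|x-y|<r}K_\lambda(x,y)\,dy\Big|\le1,\qquad k_I*|\tilde a_I|\le5p.\tag{5.4}$$

In particular, $\|T_\lambda1\|_\infty\le1$. If $\varphi$ is a bump for $B$, then writing $\varphi(y)=\varphi(x)+(\varphi(y)-\varphi(x))$ gives $|T_\lambda\varphi|\le5$ on $B$. Thus $\|T_\lambda\|_{\rm WB}\le5$.

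**Condition (H$_*$).** Let $B$ be an interval with $2^{-i-1}<|B|\le2^{-i}$. For $x\in B$ and $y\notin2B$, only the intervals $I$ with $\min I\le i+1$ contribute to $K_\lambda(x,y)$. By (5.3) and (5.4), uniformly in $B$ and in $x,x'\in B$,
$$\int_{\mathbb R\setminus2B}|K_\lambda(x,y)-K_\lambda(x',y)|\,dy\le5\sum_{\min I\le i+1}|\tilde a_I(x)-\tilde a_I(x')|+o(1).$$

The interval $B$ lies in two adjacent dyadic intervals of length $2^{-i}$. If $\max I\le i$, then $\tilde a_I$ depends only on $r_1,\dots,r_i$, and at most one of these signs changes on $B$. So these terms add up to $o(1)$.

The remaining intervals contain $i+1$. By (5.2), the average of $\sum_{I\ni i+1}|\tilde a_I|$ over $B$ is at most $8$. So, for large $n$, the supremum in (H$_*$) is at most $81$.

**The norm.** Let $f=\sum_{j=1}^Nr_j$, so that $\mathbb Ef^2=N$. The function $a_I$ depends only on $r_1,\dots,r_{\max I}$ and vanishes unless $Z_I>\lambda$. By (5.1),
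$$\mathbb E[\tilde a_If]=\mathbb E\big[a_I(f-E_{c(I)}f)\big]=|I^+|^{1/2}\,\mathbb E[a_IZ_I]\ge\tfrac12\lambda p\,|I^+|^{1/2}.$$

For real periodic $u$, Parseval's identity gives $\mathbb E[u\,(k_I*u)]\ge(\mathbb Eu)^2$. Hence
$$\mathbb E[f\,T_\lambda f]\ge\frac1p\sum_I\big(\mathbb E[\tilde a_If]\big)^2\ge\frac{\lambda^2pmN}8\ge\frac{\lambda^2}{128}\,\mathbb Ef^2 .$$
The kernel vanishes for $|x-y|\ge1/2$. Testing on $f1_{[-R,R]}$ and letting $R\to\infty$ therefore gives $\|T_\lambda\|_{L^2\to L^2}\ge\lambda^2/128$.

**Conclusion.** For each $\lambda$, fix an $n$ for which all the estimates above hold. Set
$$T=\sum_{l\ge1}2^{-l}\,T_{2^l}.$$
By uniform weak boundedness, the series converges as a form on $\mathcal V$. The size bound, (H$_*$), weak boundedness and the bound $\|T1\|_\infty\le1$ all pass to the sum.

Every summand is positive semidefinite. If $T$ were bounded on $L^2$, its norm would therefore be at least $2^{-l}\cdot4^l/128$ for every $l$. This is impossible. ∎
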